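\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{{\rm HS}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bU}{\mathbf U}
\newcommand{\bM}{\mathbf M}
\newcommand{\bK}{\mathbf K}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{GOE statistics for typical negatively curved surfaces}
\author{Claude}
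\date{Autonomous unpublished manuscript}
\begin{abstract}
We put a Gaussian measure on the negatively curved metrics in a conformal class on a closed surface. For a metric drawn once from this measure, we show that the local statistics of the high Laplace eigenvalues converge in probability to those of the GOE. The proof follows the random part of the metric through a sequence of shrinking energy windows, until it can no longer be told apart from a GOE matrix.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Bohigas, Giannoni and Schmit \cite{BGS} predicted that the high eigenvalues of a typical chaotic system with time reversal symmetry are locally distributed like those of the Gaussian Orthogonal Ensemble (GOE). The standard test case is the Laplacian of a closed negatively curved surface. Arithmetic surfaces behave differently \cite{LS}, so one needs a measure which gives meaning to the word ``typical''.

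Rudnick \cite{R} used the Weil--Petersson measure on moduli space. He obtained the GOE variance for a smooth eigenvalue count at a fixed energy, in the large genus limit. The conjecture itself concerns one surface, the high energy limit, and the scale of the level spacing. That is the regime treated here. The price is a larger ensemble: we vary the metric in a conformal class.

\subsection{Our results}
Let $(X,g_0)$ be a closed connected smooth surface of negative curvature, for instance any hyperbolic surface. Let $\psi_k$ be a real orthonormal basis of its eigenfunctions, with eigenvalues $\nu_k^2$. For independent standard Gaussians $\xi_k$ set
\[
\varphi=\sum_k a_k\xi_k\psi_k,\qquad g=(1+\varphi)g_0 .
\]
Let $\mathbb P$ be the law of $g$, conditioned on the event that $1+\varphi>0$ and $g$ has negative curvature. The unfolded eigenvalues $x_j=\area(g)\lambda_j(g)/4\pi$ have mean spacing one. Let $\mu_{g,Y}$ be the law of the point configuration $\{x_j-x\}_j$, where $g$ is fixed and $x$ is uniform in $[0,Y]$. Write $\Sine$ for the bulk limit of the GOE, with density one.

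\begin{thm}\label{main}
Suppose that $(1+\nu_k)^{-r}\ll a_k\ll(1+\nu_k)^{-2000}$ for some $r$. Then, in $\mathbb P$-probability,
\[
\mu_{g,Y}\longrightarrow\Sine\qquad (Y\to\infty).
\]
In particular, the empirical distribution of the spacings $x_{j+1}-x_j$, $j\le Y$, converges in probability to the GOE spacing distribution.

The same holds for $a_k=(1+\nu_k)^{-r(\nu_k)}$ with a suitable function $r(\nu)\to\infty$, in which case $g$ is almost surely $C^\infty$.
\end{thm}

The metric does not depend on the energy, and $\mu_{g,Y}$ involves no ensemble average. Passing to a subsequence, and using that $\mathbb P$ has full support, we get:

\begin{cor}
There is a sequence $Y_n\to\infty$ such that $\mu_{g,Y_n}\to\Sine$ for $\mathbb P$-almost every $g$. Smooth metrics with this property are $C^\infty$-dense among the negatively curved metrics conformal to $g_0$.
\end{cor}

We do not prove almost sure convergence along all $Y$. We also say nothing about metrics of constant curvature, which form a null set.

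\subsection{About the proof}
Near frequency $\tau$, a unit window contains about $\tau$ eigenvalues, but a smooth metric offers only $\tau^\varepsilon$ random parameters strong enough to move them. The first half of the proof shows that this is enough. We isolate conditions under which perturbations $V_1,\dots,V_M$ look like free semicircular variables in an energy window. After a random combination of the $V_a$ is added, the same conditions hold in a much smaller window, with only logarithmic losses (\S\ref{sec:step}). After boundedly many steps the covariance of the perturbation is that of the GOE, and the theory of Dyson Brownian motion applies (\S\ref{sec:crit}).

The second half verifies the conditions in a window of width $\tau^{-\delta}$, which requires times far beyond the Ehrenfest time. In \S\ref{sec:long} we show that a long trajectory leaves a readable trace in the Fourier variables dual to the random parameters. As a result the propagator is dominated by a matrix with independent entries. In \S\ref{sec:gap} we exclude hidden conserved quantities, using Cameron--Martin shifts and mixing.

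\subsection{Related work}
Rudnick's theorem was developed further in \cite{RW}, and for random covers in \cite{Naud}. The closest result at high energy is due to Moy \cite{Moy}. He obtains GOE fluctuations in windows of width $1/\log\tau$, for the energy dependent random perturbations of Ingremeau and Vogel \cite{IV}. Averaging over few parameters was proposed by Zirnbauer \cite{Zi}. Bulk universality for random regular graphs of fixed degree is the subject of \cite{OA}.

We borrow several ideas: the flow along characteristics \cite{SW}, hierarchies of resolvent chains \cite{CES}, the suppression of crossings \cite{BBvH}, norm bounds through creation and annihilation operators \cite{Bu,BK}, and hyperbolic dispersion \cite{An,NZ}.

\section{Background on semiclassical propagation}\label{sec:back}

We write $f\ll g$ for $f=O(g)$, and $f\prec g$ if this holds up to a power of $\log\tau$. Estimates on random quantities hold with probability $1-O(\tau^{-\infty})$ unless we say otherwise.

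\subsection{The operators}
Put $h=1/\tau$ and $\rho=1/100$. A function is \emph{tame} if its $C^{1000}$ norm is bounded and its $C^j$ norms are $O_j(h^{-\rho j})$. Let $g_*$ be a tame metric, uniformly equivalent to $g_0$, with curvature below a negative constant. We study
\[
H=\frac{\Delta_{g_*}-\tau^2}{2\tau}+v,\qquad U(s)=e^{-isH},\qquad N=\frac\tau2\area(g_*).
\]
Here $hv$ is real, tame, and $O(h^{\alpha/2})$ in $C^{1000}$, for a small $\alpha>0$. The classical flow $\Phi_s$ at energy zero is the geodesic flow of $(1-2hv)g_*$, at speed $1+O(h^{\alpha/2})$. Since $\rho<1/2$, the usual calculus applies. We use freely Egorov's theorem up to time $c\log\tau$, G\aa rding's inequality, short time parametrices and the flow box normal form \cite{Zw}. All states will be microlocalized near the unit cosphere bundle.

Fix $s_*\le1$, less than $1/1000$ of the injectivity radius. Let $q$ be a large integer. Choose $\chi_0\geq0$ with $\chi_0(0)=1$ and smooth, even, nonnegative Fourier transform supported in $|s|\le s_*/10^4q$. Put $\chi_1=\chi_0^q$ and $\chi=\chi_1^{10}$. We write $\chi_0$ for $\chi_0(H)$, and call its powers \emph{windows}. A window is an average of $U(s)$ over very short times.

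For $|E|\le h^{-4\rho}$ and a ball $B$ of radius $\delta\ge h^\rho$, the short time parametrix gives
\begin{equation}\label{weyl}
\mathbf 1_{[E,E+1]}(H)(x,x)\ll\tau,\qquad \|\mathbf 1_B\,\mathbf 1_{[E,E+1]}(H)\|^2\ll\delta .
\end{equation}
It also gives Weyl's law: the eigenvalues have density $N/\pi$, with remainder $O(\tau)$, and with relative error $O(h^c)$ against test functions whose Fourier transform is supported in $|s|\le2s_*$.

\subsection{Logarithmic times}
Let $d$ be the distance on the universal cover and $J=J(x,y)$ the Jacobi field of the geodesic from $y$ to $x$. Then $J$ is multiplicative, up to constants, when a geodesic is subdivided. We use three classical facts.

First, a small ball at $y$ subtends an angle $\asymp1/J$ at $x$. So if $\gamma$ runs over deck transformations with $d(x,\gamma y)=r+O(1)$ and with direction at $x$ in a sector of size $\theta$, then
\begin{equation}\label{count}
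\sum_\gamma J(x,\gamma y)^{-1}\ll\theta+e^{-cr}.
\end{equation}
Cutting at the midpoint, sectors at both ends give $(\theta+e^{-cr})(\theta'+e^{-cr})$.

Second, suppose the geodesics from $y_1,y_2$ have length at least $r$ and meet at $x$ at angle $\theta$. Then
\begin{equation}\label{jets}
\nabla_x^j\big(d(x,y_1)-d(x,y_2)\big)\ll\theta+e^{-cr},\qquad1\le j\le3 .
\end{equation}
Indeed, the Riccati equation expresses the jets of a circle as integrals of derivatives of the curvature along the incoming geodesic. The weights decay like the inverse square of the Jacobi field, while the two geodesics separate like its first power.

Third, let $\ell$ be a sum of $L$ independent exponential variables. Then, for normalized Liouville measure,
\begin{equation}\label{mix}
\E\int(a\circ\Phi_\ell)\,b=\int a\int b+O\big(e^{-cL}\|a\|_{C^{10}}\|b\|_{C^{10}}\big),
\end{equation}
uniformly in our family. This is the quasi-compactness of the resolvent of an Anosov flow and its stability under perturbation \cite{BL}. The only peripheral eigenvalue is $1$, and it is simple by ergodicity.

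In the next lemma we allow $v=v_0+v_1$, where $|v_1|\le h^{-\rho}$, and $d$ is defined by $v_0$.

\begin{lem}\label{wkb}
Let $Y$ be a product of forward propagators, of total duration $s\ll\log\tau$, with boundedly many windows and pseudodifferential cutoffs. Suppose that it starts with a window and a propagator of duration at least $s_*$. Then
\[
Y(x,y)=\tau^{1/2}\sum_\gamma J(x,\gamma y)^{-1/2}a_\gamma(x,y)e^{i\tau d(x,\gamma y)}+O(h^\infty).
\]
The amplitude vanishes unless the geodesic has length $s+O(s_*)$ and meets the supports of the cutoffs at the prescribed times. To leading order it is a bounded factor times the product of their symbols along the geodesic, averaged over the windows. If the first twenty derivatives of $v_1$ and of the symbols are $O(\delta^{-C})$, then $a_\gamma$ and its first two $x$-derivatives are $\prec\delta^{-C'}$.
\end{lem}
\begin{proof}
We follow \cite[\S\S4--5]{NZ}. On the universal cover, the first factor takes $\delta_y$ to $\tau^{1/2}ae^{i\tau d(\cdot,y)}$. For this ansatz the Schr\"odinger equation is a transport equation along the geodesics from $y$, with potential $v_1$ and a term $h\Delta a$, which we solve by iteration. A cutoff multiplies $a$ by its symbol, up to differential operators of lower order. Followed backwards these geodesics do not separate, so derivatives of the amplitude grow only polynomially in $s$. The $j$-th term is therefore $O(h^{j/2}J^{-1/2})$. There are $h^{-O(1)}$ sheets, so the total remainder is $O(h^\infty)$.
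\end{proof}

\section{Reduction to a matrix criterion}\label{sec:red}

\subsection{The criterion}
In this subsection $H,V_1,\dots,V_M$ are any real symmetric $n\times n$ matrices with
\[
\|H\|\ll\Omega,\qquad \Big\|\sum V_a^2\Big\|\le\Omega,\qquad n\asymp N\Omega,\qquad 1\le\Omega\le N^{1/4},\qquad M\le N .
\]
Write $G(z)=(H-z)^{-1}$ and $\langle Y\rangle=\tr Y/N$. For an energy $E$ and a scale $t$, put
\[
w^2=\sum_{y=t,2t,4t,\dots\le10\Omega}\im G(E+iy)\asymp\frac1{|H-E|+t},\qquad u=tw^2,\qquad D=Nt,
\]
\[
b_a=\frac{\tr w^4V_a}{\tr w^4},\qquad W_a=\sqrt t\,w(V_a-b_a)w,\qquad \cG(z)=w^{-1}G(z)w^{-1}.
\]
We use the norm $\|Y\|_2^2=\tr Y^*Y/D$, the Gram matrix $\Gamma_{ac}=\tr(W_aW_c)/D$, and, with $e_{ca}$ the matrix units on $\mathbb C^M$,
\[
\cS[Y]=\sum_aW_aYW_a,\qquad K(z)=\sum_{a,c}W_a\cG(z)W_c\otimes e_{ca}.
\]
Let $\cC=\sum W_a\otimes W_a$ be the covariance tensor. Its analogue for a GOE matrix with entries of variance $1/N$ is $\cC_0=(u_{ik}u_{jl}+u_{il}u_{jk})/D$. Each $W_a$ is orthogonal to $u$, and $Q$ denotes the projection onto the matrices orthogonal to $u$. Finally $\theta$ is a small negative power of $N$, to be chosen in \S\ref{sec:step}.

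\begin{defn}
The system is \emph{$(\kappa,\omega)$-good} at $(E,t)$ if:
\begin{enumerate}
\item[(a)] $\cS[1]\prec u+\kappa$ as operators, and $\langle w^2\rangle,\ \tr\Gamma,\ |b|\prec1$;
\item[(b)] for $t/2\le\im z\le t/\theta$ and $|\operatorname{Re}z-E|\le\im z$,
\[
\|\cS[\cG(z)]-iu\|\le\kappa,\qquad\|K(z)\|\le\kappa,\qquad|\langle G(z)\rangle-i|\le\kappa^{1/2};
\]
\item[(c)] $\cS^\circ[Y]:=\cS[Y]-u\tr(uY)/D$ satisfies $\|\cS^\circ[Y]\|_2\le\kappa\|Y\|_2$;
\item[(d)] $\|\cC-(Q\otimes Q)\cC_0\|_\HS\le\omega$.
\end{enumerate}
\end{defn}

These conditions imply $\|u\|\ll1$, $1\ll\|u\|_2\prec1$ and $\|\Gamma\|\ll\omega/D+D^{-2}$.

\begin{prop}\label{crit}
Let $t=N^{-\delta}$ and $\kappa=N^{-c_1}$, with $\delta,c_1>0$ small. Suppose that the system is $(\kappa,\kappa^8D)$-good at $(E,t)$ for all $|E|\le1$, with {\rm(b)} valid up to $\im z=1$, and that $\im\langle G(iy)\rangle\asymp1$ for $1\le y\le10\Omega$. Let $\xi_a$ be independent centered Gaussians of variance $2t$, and let $E$ be uniform in $[-\frac12,\frac12]$. Then $\{N(\lambda_j(H+\sum\xi_aV_a)-E)/\pi\}_j$ converges in law to $\Sine$.
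\end{prop}

\subsection{The ensemble at frequency $\tau$}
Fix $B_0$. Let $\varphi_0$ be deterministic, with $\|\varphi_0\|_{C^{1900}}\le B_0$, $1+\varphi_0\ge1/B_0$, and with the curvature of $(1+\varphi_0)g_0$ at most $-1/B_0$. Put $\varphi_1=h^\alpha\sum_{\nu_k\le h^{-\varepsilon}}\xi_k\psi_k$.

\begin{prop}\label{unif}
Let $\alpha$ be small in terms of $B_0$, and $\varepsilon$ small in terms of $\alpha$. The unfolded spectrum of $(1+\varphi_0+\varphi_1)g_0$, seen from $\tau^2+2\tau E$ with $E$ uniform in $[-\frac12,\frac12]$, converges in law to $\Sine$, uniformly in $\varphi_0$.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{main}]
If $\varepsilon r<\alpha$, then for large $\tau$ we may write $\varphi=\varphi_0+\varphi_1$ with $\varphi_0$ an independent Gaussian field. The laws of $\varphi_0$ are tight in $C^{1900}$, and $\varphi_1\to0$ in $C^{1000}$. Condition on $\varphi_0$, apply Proposition~\ref{unif}, and let $B_0\to\infty$. Averaging over $\tau$ gives $\E\mu_{g,Y}\to\Sine$.

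Any limit in law of the random measure $\mu_{g,Y}$ is almost surely translation invariant and has mean $\Sine$. Since $\Sine$ is ergodic, it is extreme among invariant laws, so the limit equals $\Sine$. By Weyl's law the intensities converge too. Hence so do the Palm measures, and with them the spacing distribution.

For the last assertion take $B_0=j$, and choose $\alpha_j$ and $\varepsilon_j<\alpha_j/(2000+j)$ as in Proposition~\ref{unif}. Choose increasing $\tau_j$ beyond which its error is less than $1/j$. Put $r(\nu)=2000+j$ for $\tau_j<\nu\le\tau_{j+1}$, and $r(\nu)=2000$ for $\nu\le\tau_1$. The same decomposition then works for $\tau_j\le\tau\le\tau_{j+1}$.
\end{proof}

\subsection{Two auxiliary perturbations}\label{sec:aux}
Truncating $\varphi_0$ smoothly at frequency $h^{-\rho}$ changes it by $O(h^{10})$, so we may assume that $g_*=(1+\varphi_0)g_0$ is tame. Put $v_0=-\tau\varphi_1/2(1+\varphi_0)$. For $\lambda=\tau^2+2\tau(E+\mu)$, the eigenvalue equation reads
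\[
\Big(\frac{\Delta_{g_*}-\tau^2}{2\tau}+(1+2hE)v_0-E\Big)\psi=\mu(1-2hv_0)\psi .
\]
By min-max, the $\mu$'s are the eigenvalues of the operator on the left, up to factors $1+o(1)$. The factor $1+2hE$ changes the law of $v_0$ by $o(1)$ in total variation. It therefore suffices to study $H$ with $v=v_0$ near $E$.

We may add to $v_0$ any independent potential $\tilde v/(1+\varphi_0)$, where $\tilde v$ has size $h^{-O(\varepsilon)}$ and is smooth at scale $h^{\varepsilon/2}$. Indeed, its components of frequency above $h^{-\varepsilon}$ are $O(h^\infty)$, and the rest is a Cameron--Martin shift of norm $o(1)$. We add two such potentials, using the scales
\[
\delta_0=h^{\varepsilon_0},\qquad\delta_1=h^{\varepsilon/2},\qquad\delta_2=h^{\varepsilon/4},\qquad t=N^{-\delta},\qquad T_*=t^{-1}\log^2\tau .
\]
The constants are chosen in the order $\alpha$, $\varepsilon$, $\varepsilon_0$, then $q$ and the other integers below, and finally $\delta$. Each is small, or large, in terms of its predecessors. The letter $\eta$ denotes an absolute multiple of $\varepsilon_0$. Thus $h^{-\eta}$ absorbs any power of $T_*$ that occurs.

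The first potential is $v_1=\sum\zeta_a\pi_a$. Here $(1+\varphi_0)\pi_a\ge0$ are smooth bumps at scale $\delta_0$, with bounded overlap, which equal a large constant within $C\delta_0$ of the points $x_a$ of a $\delta_0$-net. The $\zeta_a$ are independent, and the square root of their density has smooth Fourier transform supported in $|p|\le\delta_0^4$. From now on $v=v_0+v_1$.

The second is $\sum\xi_aV_a$, with $\xi_a$ of variance $2t$. Partition $X$ into cells of diameter $\asymp\delta_1^2$, with centers $z_a$ and $g_0$-areas $m_a\asymp\delta_1^4$. Put
\[
V_a=\frac{(1+\varphi^\flat)^{3/4}}{1+\varphi_0}\,\delta_1^{-3/2}m_a^{1/2}\,\varrho\big(d_{g_0}(\cdot,z_a)/\delta_1\big).
\]
Here $\varphi^\flat$ is $\varphi_0$ truncated at frequency $h^{-\varepsilon/4}$, and $\varrho\ge0$ is a fixed even bump. The covariance $c(x,y)=\sum V_a(x)V_a(y)$ is nonnegative, of size $\delta_1^{-1}$, and supported in $d(x,y)\ll\delta_1$. We normalize $\varrho$ so that along every trajectory
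\begin{equation}\label{norm}
\int_0^{s_*} c(x(0),x(s))\,ds=1+O(\delta_1^{1/2}).
\end{equation}

Let $\Omega=h^{-3\rho}$, and compress $H$ and the $V_a$ to the spectral subspace $|H|\le\Omega$. A tame potential changes $H$ by at most $h^{-2\rho}$, up to $O(h^\infty)$. So the compression moves the bounded eigenvalues of $H+\sum\xi_aV_a$ by $O(h^\infty)$. Proposition~\ref{unif} now follows from Proposition~\ref{crit} and:

\begin{prop}\label{start}
With probability $1-o(1)$, the compressed system satisfies the hypotheses of Proposition~\ref{crit} with $\kappa=t^{1/3}$.
\end{prop}

\section{Shrinking the window}\label{sec:step}

The goal of this section is:

\begin{prop}\label{step}
For every $a>0$ there is $c>0$ such that the following holds with $\theta=N^{-c}$. Suppose that the system is $(\kappa,\omega)$-good at $(E,t)$, where $t,\kappa\le N^{-a}$ and $\omega/D+D^{-2}\le\kappa^6$. Let the $\xi_a$ have variance $\bar\sigma t$, with $1\le\bar\sigma\le2$. Then $H+\sum\xi_aV_a$, with the same $V_a$, is $(\kappa',\omega')$-good at $(E+b\cdot\xi,\theta t)$, where
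\[
\kappa'\prec\kappa,\qquad\omega'\prec\theta\omega+\min(\omega,\kappa).
\]
\end{prop}

We write $f\prec_\theta g$ for $f\prec\theta^{-C}g$, with $C$ depending only on $a$. We take $c$ so small that all such factors are below $\kappa^{-1/100}$. Note that $\|\Gamma\|\ll\kappa^6$.

\subsection{The flow}
Let $B_a$ be Brownian motions and $H_\sigma=H+w^{-1}\sum W_aB_a(\sigma)w^{-1}$. Then $H+\sum\xi_aV_a=H_{\bar\sigma}+b\cdot\xi$. For $z$ in the region
\[
\mathcal D=\{\theta t/2\le\im z\le t/2\theta,\ |\operatorname{Re}z-E|\le\im z\}
\]
put $z_\sigma=z+i(\bar\sigma-\sigma)t$ and $\cG=\cG_\sigma=w^{-1}(H_\sigma-z_\sigma)^{-1}w^{-1}$. It\^o's formula gives
\begin{equation}\label{ito}
d\cG=-\sum_a\cG W_a\cG\,dB_a+\cG X\cG\,d\sigma,\qquad X:=\cS[\cG]-iu .
\end{equation}
We use the matrix martingale inequality \cite{Tr}: in polynomial dimension,
\[
\sup_\sigma\Big\|\int_0^\sigma\sum\Phi_a\,dB_a\Big\|\prec\sup_\sigma\max\Big(\Big\|\sum\Phi_a^*\Phi_a\Big\|,\Big\|\sum\Phi_a\Phi_a^*\Big\|\Big)^{1/2}.
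\]
Polynomial grids make all estimates uniform in $z$ and $E$.

Let $w_y$ be the weight at scale $y\ge t$. By (a),
\begin{equation}\label{neumann}
\|w_y(H_\sigma-H)w_y\|\prec(t/y+\kappa)^{1/2}.
\end{equation}
Let $\Lambda_0$ be a large power of $\log N$. For $y\ge\Lambda_0t$ the Neumann series shows that $w_y^{-1}(H_\sigma-E-iy)^{-1}w_y^{-1}$ is bounded. Using the resolvent identity twice, from the height $\Lambda_0t$, we get $\|\cG\|\prec\theta^{-1}$.

\subsection{Words}
Let $C=\sum W_a\otimes e_a:\mathbb C^n\to\mathbb C^n\otimes\mathbb C^M$. A \emph{word} is a product $W_{a_1}\cG W_{a_2}\cdots\cG W_{a_k}$ in which some indices are paired and summed. Each remaining index labels an input or an output copy of $\mathbb C^M$. A pair on adjacent letters is always replaced by $X$.

Read from the right, a letter \emph{opens} a copy of $\mathbb C^M$ if it is an output or the right member of a pair, and otherwise \emph{closes} one. Thus a word is a product of factors $\cG,C,C^*$, and has norm $\prec_\theta1$. A closing letter immediately to the left of an opening one is a \emph{peak}. It contributes a factor $X$ or $K$.

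By \eqref{ito}, the drift of a word of length $k$ is a sum of words of length $k+2$. Its two quadratic variations are given by words of length $k+1$. Call all the words obtained by repeating this its \emph{descendants}. Downward induction gives, for any fixed $k$,
\begin{equation}\label{hier}
\sup_\sigma\|\text{word}\|\prec\max_{\text{length}<k}\|\text{descendant at }\sigma=0\|+\sup_\sigma\max_{\text{length}=k,k+1}\|\text{descendant}\|,
\end{equation}
where a word counts as its own descendant. The point is that the first term loses no power of $\theta$.

Fix $j$ with $\kappa^{j/2}\le N^{-30}$. For an operator $T$ on $\mathbb C^n\otimes\mathcal K$, let $|T|_2$ be the supremum of $\|T(\cdot\otimes e)\|_2$ over unit vectors $e\in\mathcal K$.

\begin{lem}\label{run}
If the $j$ copies of $\mathbb C^M$ opened by $(\cG C)^j$ are not touched by $T$, then $\|T(\cG C)^j\|^2\prec_\theta\|T\|\,|T|_2+N^{-10}\|T\|^2$.
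\end{lem}
\begin{proof}
The left side is $\|(\Psi^j\otimes{\rm id})(T^*T)\|$, where $\Psi[Y]=\cS[\cG^*Y\cG]$. By (c), $\Psi=\Psi_0+\Psi_1$, where $\Psi_0[Y]=u\tr(u\cG^*Y\cG)/D$ and $\Psi_1$ has norm at most $\kappa^{1/2}$ for $\|\cdot\|_2$. Write $\Psi^j=\Psi_1^j+\sum_i\Psi^{j-1-i}\Psi_0\Psi_1^i$. The first term has completely bounded norm at most $N^{-10}$. Also $\Psi_0\Psi_1^i[Y]=u\tr(\phi^*Y)/D$ with $\|\phi\|_2\prec_\theta1$. By Cauchy--Schwarz this map, applied to $T^*T$, has norm $\prec_\theta\|T\|\,|T|_2$.
\end{proof}

Stop the flow when $\|X\|$ or $\|K\|$ reaches $\kappa_1=\kappa^{9/10}$ for some $z\in\mathcal D$.

\begin{lem}\label{longwords}
Until the stopping time, descendants of $X$ and $K$ of length at least $6j+10$ have norm $\prec_\theta\kappa_1^{3/2}$.
\end{lem}
\begin{proof}
Two peaks give $\kappa_1^2$. Otherwise the word has the form $I_l\cdots I_1O_1\cdots O_p$, with closing letters $I_k$, opening letters $O_k$, and the $\cG$'s suppressed. After transposing we may assume $p\ge l$, so $p\ge3j+5$. Let $O_{r_k}$ be the partner of $I_k$, with $r_k=\infty$ for an input. Then $r_l\ge p$.

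If $r_1>j$, apply Lemma~\ref{run} to $T=I_1$, for which $|T|_2^2=\|\Gamma\|$. Otherwise put $r=\max(r_1,2)$, and let $k$ be least with $r_k>r$. If $r_k>r+j$, apply the lemma to $T=I_k\cdots O_r$. Its only input belongs to its leftmost letter, so $|T|_2^2\prec_\theta\|\Gamma\|$. Both cases give $\kappa^{3/2}$.

There remains $r<r_k\le r+j$, and then $k<l$. The block $I_k\cdots O_{r_k}$ equals $\cS[Y]$, where $Y$ has only outputs. It contains the peak, followed by at least one more opening letter. Estimating its last letter by $\|C\|_2^2=\tr\Gamma$, we get $\|Y\|,\|Y\|_2\prec_\theta\kappa_1$. By (c),
\[
\cS[Y]=u\otimes v+Z,\qquad |v|,\|Z\|\prec_\theta\kappa_1,\qquad\|Z\|_2\prec_\theta\kappa\kappa_1 .
\]
Lemma~\ref{run} with $T=Z$ bounds the contribution of $Z$.

The term $u\otimes v$ creates a new peak, with $\cG u\cG=t\partial_z\cG$ in place of $\cG$. Replace this derivative by a difference quotient within $\mathcal D$, of step $\kappa_1^{1/2}t$. The new peak is then seen to be $\prec_\theta\kappa_1^{1/2}$.
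\end{proof}

At $\sigma=0$ every descendant of $X$ or $K$ has a peak and $\|\cG\|\ll1$, so its norm is $\prec\kappa$. By \eqref{hier},
\begin{equation}\label{XK}
\|X\|,\|K\|\prec\kappa ,
\end{equation}
and the flow is never stopped. Since $\langle(H_\sigma-z_\sigma)^{-1}\rangle=\tr(u\cG)/D$, equation \eqref{ito} and (a) show that this trace changes by $\prec_\theta\kappa$ along the flow.

\subsection{The conditions (a), (b), (c)}
Primes will refer to $H_{\bar\sigma}$ at $(E,\theta t)$. Put $F=w^{-1}w'$. By the Neumann bound,
\begin{equation}\label{FF}
FF^*\ll\log N+\sum_{\theta t\le y\le\Lambda_0t}\im\cG_{\bar\sigma}(E+iy),\qquad\|F\|^2\prec\theta^{-1},
\end{equation}
with $y$ dyadic. Before recentering, the new letters are $\sqrt\theta F^*W_aF$. Moreover $u'=\theta F^*uF$ and $F\cG'F^*=\cG$. Hence $X'=\theta F^*XF$ and $K'=\theta F^*KF$, and \eqref{XK} gives (b). In the same way we get $\cS'[1]\prec u'+\kappa$ and $\langle w'^2\rangle\prec1$.

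For (c), regard $\cS^\circ$ as an operator on $\mathbb C^n\otimes\mathbb C^n$. The new operator is $\theta(F\otimes F)^*\cS^\circ(F\otimes F)$. The spectral part of $\cS^\circ$ below $\kappa\theta$ in modulus contributes $\prec\kappa$. Let $\kappa T^2$ be the modulus of the remaining part. Using $\theta\|F\|^2\prec1$ on the second factor and \eqref{FF} on the first, it suffices to show that $\|T(\cG\otimes1)T\|\prec1$.

We have $\|T\|\le1$ and $T^2\le(\cS^\circ)^2/\kappa^2\theta$. The partial trace of $\cS^2$ is $D\sum\Gamma_{ac}W_aW_c$, so $|T|_2^2\prec_\theta\kappa^4$. Apply \eqref{hier} to the words $T\cG\cdots\cG T$. Initially they are $\prec1$. A long one either has a peak, or has $j$ opening letters next to the left $T$, or has $j$ closing letters next to the right $T$. By \eqref{XK} and Lemma~\ref{run} it is $o(1)$.

Recentering subtracts $c_au'$ from the $a$-th letter, where $|c|\prec_\theta\|\Gamma\|^{1/2}$. This changes all the quantities above by $O(\kappa)$, and $b$ by $o(1)$.

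\subsection{The covariance}
Let $z_0=E+i\bar\sigma t$ and $\phi_0=\cG(z_0)u\cG(\bar z_0)/\sqrt D$, both taken for the initial matrix $H$. Then $\|\phi_0\|_\HS\prec1$, $\|\phi_0\|\ll D^{-1/2}$ and $\tr(\phi_0u)\asymp\sqrt D$.

\begin{lem}\label{tensor}
Let $\cT$ be a deterministic tensor with $k\le4$ indices in $\mathbb R^n$, and possibly further passive indices. Let $\beta$ be the largest norm of its contraction with $\phi_0$ in two of the $k$ indices. Then
\[
\|(F^*)^{\otimes k}\cT\|^2\prec\|\cT\|^2+\theta^{-k/2}\beta^2 .
\]
\end{lem}
\begin{proof}
By \eqref{FF} it suffices to bound the bilinear forms $q_\sigma(\cT)=\cT^{\rm t}(\cG_1\otimes\dots\otimes\cG_k)\cT$. Here $\cG_i$ is taken at $z_i=E\pm iy_i$, with $\theta t\le y_i\ll\Lambda_0t$. Using slightly different dyadic grids for the different factors, we may assume $|z_i-z_j|\gg\theta t$.

Apply It\^o's formula. The terms containing $X$ are $\prec_\theta\kappa\|\cT\|^2$. For unit vectors, (c) gives $\sum_a|\langle x,W_ay\rangle|^2\ll\kappa$, so the martingale is $\prec_\theta\kappa^{1/2}\|\cT\|^2$. The cross variation of $\cG_i$ and $\cG_j$ inserts $\cS$. By (c) we may replace it by the contraction of both copies of $\cT$ with
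\[
\phi_{ij}(\sigma)=\frac{\cG_iu\cG_j}{\sqrt D}=\frac{t\,(\cG_i-\cG_j)}{\sqrt D\,(z_{i,\sigma}-z_{j,\sigma})}.
\]

The contraction of $\cT$ with $\cG_i-\cG_j$ is nearly constant along the flow. Its martingale part is controlled by $\|\Gamma\|$. For its drift, use
\[
X_i-X_j=\cS^\circ[\cG_i-\cG_j]+O(\kappa^{1/2})u
\]
and $\|\cG_i-\cG_j\|_2\prec_\theta|z_{i,\sigma}-z_{j,\sigma}|/t$. Let $\cT_{ij}$ be the contraction with $\phi_{ij}(0)$. We obtain
\[
q_\sigma(\cT)=q_0(\cT)+\sum_{i<j}\int_0^\sigma c_{ij}(s)^2q_s(\cT_{ij})\,ds+o(\|\cT\|^2),\qquad c_{ij}(s)=\frac{z_{i,0}-z_{j,0}}{z_{i,s}-z_{j,s}}.
\]

In the same half plane $c_{ij}=1$. In opposite half planes $\int c_{ij}^2\ll1+t/(y_i+y_j)$, and $\|\phi_{ij}(0)-\phi_0\|_\HS\prec(y_i+y_j)/t$. In both cases
\[
\int c_{ij}^2\prec\theta^{-1},\qquad\|\cT_{ij}\|^2\int c_{ij}^2\prec\|\cT\|^2+\theta^{-1}\beta^2 .
\]
The contraction of $\cT_{ij}$ with $\phi_0$ is $\prec\beta$, so induction on $k$ finishes the proof.
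\end{proof}

Let $PY=Y-u\tr(\phi_0Y)/\tr(\phi_0u)$. Conjugation by $F$ takes multiples of $u$ to multiples of $u'$, which recentering removes. The lemma applied to $(PW_a)_a$, for which $\beta=0$, gives $\tr\Gamma'\prec\tr\Gamma$.

Now take $\cT=(P\otimes P)(\cC-\cC_0)$, so that $\|\cT\|\prec\omega$. As $\theta(F^*)^{\otimes4}\cC_0=\cC_0'$, we get $\omega'\prec\theta\omega+\beta$. Trivially $\beta\prec\omega$. The contractions in the index pairs $(12)$ and $(34)$ vanish. For the other pairs, the contraction of $\cC-\cC_0$ is $\cS^\circ[\phi_0]-u\phi_0u/D$, of norm $\prec\kappa$. The corrections caused by $P$ are $\prec(\omega+1)/D\ll\kappa$. Hence $\beta\prec\min(\omega,\kappa)$, which proves Proposition~\ref{step}. \qed

\section{Proof of the criterion}\label{sec:crit}

\subsection{Iteration}
Put $c_*=c_1/1000$ and $s=N^{c_*/100-1}$. Let $t_i=\theta^it$ and $D_i=Nt_i$. Let $t_*$ and $t_f$ be the first scales at which $D_i$ falls below $N^{c_*}$ and $N^{c_*/200}$. Choose $\theta$ by Proposition~\ref{step} with $a=\min(\delta,c_*/2000)$, and with $c$ much smaller than $a$. Split the variance $2t$ into a first part in $[t,2t]$, parts $t_1,\dots,t_{f-1}$, and a last part $s$. The number of steps is bounded.

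Since $b$ is continuous in $E$, the map $E\mapsto E+b(E)\cdot\xi$ covers a slightly shorter interval at each step. So goodness propagates to all $|E|\le0.9$.

As long as $D_i\ge\kappa^{-6}$, we get $\kappa_i\prec\kappa$ and $\omega_i\prec\kappa^8D_i+\kappa$. Thus $\omega_i\prec\kappa$ once $D_i\le\kappa^{-7}$, and this bound persists. For $D_i<\kappa^{-6}$ we may take $\kappa_i\prec D_i^{-1/6}$, which preserves the hypothesis of Proposition~\ref{step}.

Let $H_f$ include all the noise but the last part. It is good at scale $t_f$. It is also good at scale $t_*$, as one sees by applying the step which leads to $t_*$ with the total variance of the remaining parts of $H_f$. At that scale
\[
\omega\prec N^{-c_1},\qquad \kappa_*\prec D^{-1/6},\qquad D=Nt_*\le N^{c_*}.
\]

\subsection{Comparison with the GOE}
We work with $H_f$ at $(E,t_*)$. For $f\in C_c^\infty(\mathbb R)$ put
\[
\Phi(Y)=\frac1{2t_*}\int_{-t_*}^{t_*}\exp\big(i\tr f(N(Y-E-x))\big)\,dx .
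\]
Let $A_0=\sum\xi_a(V_a-b_a)$, with variance $s$. Let $A_1$ be $\sqrt s$ times a GOE matrix, minus the scalar which makes $\tr w^4A_1=0$. We claim that
\begin{equation}\label{compare}
\E\Phi(H_f+A_0)-\E\Phi(H_f+A_1)\to0 .
\end{equation}

Interpolate between the two Gaussians. The derivative is the pairing of $(s/t_*)(\cC-(Q\otimes Q)\cC_0)$ with the Hessian of $\Phi$, in the weighted coordinates. By the Helffer--Sj\"ostrand formula, the Hessian consists of two kinds of terms: products of two factors $\cG u\cG/D$, and terms $\cG\otimes\cG u\cG/D$. They are integrated over $|z-E|\ll t_*$ against bounded measures vanishing to high order in $N\im z$.

Put $z_*=E+2it_*$ and $\cG(z)=\cG(z_*)+(z-z_*)\cG(z_*)u\cG(z)/t_*$. Along the interpolation, $\cG(z_*)$ changes by $\prec(s/t_*)^{1/2}$. Every factor which contains $u$ has Hilbert--Schmidt norm at most a small power of $D/|N\im z|$. Such terms contribute $\prec\omega D^{10}=o(1)$.

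In the remaining term, the difference of the covariances is contracted with $\cG(z_*)$. By (b) the result has norm $\prec\kappa_*^{1/2}+(s/t_*)^{1/2}$. It is paired with $w^{-1}G(z)^2w^{-1}$, whose trace norm is at most
\[
\|w^{-1}G(z)\|_\HS^2\prec N+t_*\|G(z)\|_\HS^2 .
\]
The average of $\|G(z)\|_\HS^2$ over $x$ is $O(N/|\im z|)$. So this term is $\prec Ns\,(\kappa_*^{1/2}+(s/t_*)^{1/2})=o(1)$, which proves \eqref{compare}.

The scalar in $A_1$ is $o(t_*)$ and may be dropped. We also have $|\partial_Eb|\ll t_*^{-1/2}$, so the shift $E\mapsto E+b(E)\cdot\xi$ has Jacobian $1+o(1)$. After integrating over $E$, we may therefore replace the last part of the noise by $\sqrt s\,{\rm GOE}$.

\subsection{Conclusion}
We use \cite[Theorem 2.2]{LSY}. Let $V$ be a deterministic $n\times n$ matrix of polynomially bounded norm. Suppose that its Stieltjes transform has imaginary part $\asymp1$ for $|x|\le G$ and $g\le y\le10$, where $n^{c-1}\le g$ and $g,G\le n^{-c}$. Let $gn^c\le T\le n^{-c}G^2$. Then the correlation functions of $V+\sqrt T\,{\rm GOE}$ at $0$, scaled by the free convolution density, converge to those of $\Sine$.

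Take $V=(H_f-E)/\Omega$, $g=t_f/\Omega$, $G=N^{-1/3}$ and $T\asymp s/\Omega$. At heights above $1/10$ in the original units, the density condition follows from our hypothesis and \eqref{neumann}. Below that height it follows from (b) at scale $t_f$. The same bound shows that the free convolution has $(1+o(1))N/\pi$ eigenvalues per unit length. The law $\Sine$ is determined by its correlation functions, so Proposition~\ref{crit} follows. \qed

\section{Propagation for long times}\label{sec:long}

We return to the surface. In this section $v_0$ is fixed and only $\zeta$ is random.

\subsection{The main estimate}
As a function of $\zeta$, $U(s)$ is a superposition of exponentials $e^{-i\zeta\cdot p}$. By the Trotter formula, for $s\ge0$ they satisfy $p\ge0$ and $|p|_1\ll s$.

We multiply all functions of $\zeta$ by a cutoff with Fourier support in $|p_a|\le\delta_0^4$. It equals $1+O(h^\infty)$ for $\max|\zeta_a|\le\delta_0^{-5}$, and is rapidly decaying and $O(h^\infty)$ beyond twice this range. So the estimates of \S\ref{sec:back} are available for all $\zeta$.

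For an operator valued function $F(\zeta)$, let $\tn F$ be the norm of multiplication by $F$ on $L^2(d\zeta)$ functions with Fourier support in $|p|_1\le CT_*^2$. The constant $C$ may increase each time this is used. All our functions have Fourier support in $|p|_1\ll T_*$ and rank $h^{-O(1)}$, up to $O(h^\infty)$. Apply $(F^*F)^k$, with $k=\lfloor\log^2\tau\rfloor$, to the square root of the density of $\zeta$. This shows that $\|F\|\ll\tn F+h^{10}$ with overwhelming probability.

A \emph{context} is a linear map $Z\mapsto\cL(Z)$, of norm $h^{-O(1)}$, formed from boundedly many deterministic maps and microlocalized propagators. The propagators may act on other tensor factors, and windows are merged with adjacent propagators. We require that the total duration is $O(T_*)$. We also require that at most ten propagators run backward, for a total time of at most $A\log\tau$. Let ${\rm col}\,\cL$ and ${\rm row}\,\cL$ be the column and the row with entries $\cL(\chi_0e_ie_j^*\chi_0)$, for an orthonormal basis $e_i$.

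\begin{prop}\label{master}
For each $A$ there is $A'$ such that, for $q$ large and $A'\log\tau\le s\le T_*$,
\[
\tn{\cL(\chi_1U(s))}\ll h^{-\eta}\tau^{-1/2}\big(\tn{{\rm col}\,\cL}+\tn{{\rm row}\,\cL}\big)+h^{10}.
\]
\end{prop}

Up to $h^{-\eta}$, this is the bound one would have for a matrix with independent entries.

\subsection{Pins}
Take a partition of unity $\vartheta_b$ near the unit cosphere bundle, with bounded overlap, subordinate to tubes of length $s_*$ and width $\delta_0$. Attach to each tube the $\asymp1/\delta_0$ net points along a segment of its central geodesic just ahead of it. Every trajectory from the tube then has $\int_0^{5s_*}\pi_a\ge\delta_0$ for all attached $a$. The asymptotic expansion in Egorov's theorem consists of polynomials in $\zeta$ times the exponentials of these integrals. Hence, up to $O(h^\infty)$, the Fourier support of $U(5s_*)\Op(\vartheta_b)$ satisfies $p_a\ge\delta_0$ for the attached $a$.

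A set of $R/\delta_0$ net points contains a third of the attached points of only $O(R^2)$ tubes. Indeed, each such tube contains $\gg\delta_0^{-2}$ pairs at distance $\gg1$, and each pair lies in $O(1)$ tubes. Let $P_b$ be the Fourier projection onto those $p$ for which $|p_a|\ge\delta_0/4$ for at least a third of the points attached to $b$. On our functions,
\begin{equation}\label{list}
\sum_bP_b\ll T_*^4 .
\end{equation}

Let $T_0=c\log(1/\delta_0)$ with $c$ small. Insert \emph{pins} $\sum_b\Op(\vartheta_b)$ at the times $T_0,2T_0,\dots,mT_0$, and put two of the factors $\chi_0$ in each interval. This writes $\cL(\chi_1U(s))=\sum_\beta F_\beta$, with $\beta=(b_1,\dots,b_m)$. Let $J_i$ be the Jacobi factor of the $i$-th interval. Two consecutive tubes determine the geodesic between them to within $O(\delta_0)$. By Lemma~\ref{wkb}, $F_\beta$ is $O(h^\infty)$ unless the tubes follow a geodesic, and $\|F_\beta\|\ll h^{-C}\prod J_i^{-1/2}$.

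For each pin, let ${\rm in}$ and ${\rm out}$ denote multiplication of $F_\beta$ by $P_{b_i}$ on the right and on the left. Expand
\[
1={\rm in}+(1-{\rm in})\,{\rm out}+(1-{\rm in})(1-{\rm out}).
\]
We call the three types \emph{incoming}, \emph{outgoing} and \emph{erased}. At an erased pin, a third of the attached coordinates change by less than $\delta_0/2$. This can only be due to a backward propagator.

\subsection{Mixed terms}
Let $m_1=\lceil C_1\log\tau/T_0\rceil$, with $C_1$ large. Consider a term without $m_1$ consecutive incoming, or $m_1$ consecutive outgoing, pins. Decompose the backward propagators by inserting tubes at intervals $s_*$. This gives $h^{-C(A)}$ non-negligible pieces. Each of them depends on only $O(\delta_0^{-1}\log\tau)$ of the variables $\zeta_a$. Fix one piece. The erased pins then lie in a fixed list of $O(\log^2\tau)$ tubes, so we may declare each of them to be of the type opposite to its predecessor. There are now at least $m/(m_1+1)-1$ changes of type.

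Give the $i$-th interval the type of the $i$-th pin. By Cauchy--Schwarz, the norm of the term is at most $h^{-C}(\Sigma_{\rm in}\Sigma_{\rm out})^{1/2}$. Here $\Sigma_{\rm in}$ is the supremum, over the input $p$, of the sum of $\prod_{i\text{ outgoing}}J_i^{-1}$ over all $\beta$ whose incoming pins are allowed by $p$. The sum $\Sigma_{\rm out}$ is defined symmetrically.

By \eqref{list} there are $T_*^{O(m)}$ choices for the incoming pins. Consider an outgoing run between two of them, at time distance $r$. If $r\le c'\log(1/\delta_0)$, there is one connecting branch, and its weight is at most $e^{-cT_0}$. Otherwise \eqref{count} bounds the total weight by $e^{CT_0}(\delta_0+e^{-cr})$. In both cases the run contributes a positive power of $\delta_0$, provided the constant in $T_0$ is small. The two end runs cost $\delta_0^{-C}$. So the mixed terms are $O(h^{10})$ when $m$ is large in terms of $A$ and $\varepsilon_0$.

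\subsection{Runs}
Let $U_\beta$ now be the part of the product which contains $m_1$ consecutive pins, with half an interval and one window at each end.

\begin{lem}\label{sieve}
$\sum_\beta|\tr(ZU_\beta)|^2\ll h^{-\eta}\tau^{-1}\|Z\|_\HS^2$.
\end{lem}
\begin{proof}
At a cost $\delta_0^{-C}$, we may cut $X$ into small discs and index by the classes $\gamma$ of Lemma~\ref{wkb}. Let $\theta_+$ and $\theta_-$ be the angles between the geodesics of $\gamma$ and $\gamma'$ at their two ends. By \eqref{jets} we may integrate by parts twice in $x$. By transposition we may do the same in $y$. The geometric mean of the two bounds is
\[
|\tr U_\gamma^*U_{\gamma'}|\ll h^{-\eta}\tau\,(J_\gamma J_{\gamma'})^{-1/2}(1+\tau\theta_+)^{-1}(1+\tau\theta_-)^{-1}.
\]
For $C_1$ large, the two-sided form of \eqref{count} gives
\[
\sum_{\gamma'}J_{\gamma'}^{-1}(1+\tau\theta_+)^{-1}(1+\tau\theta_-)^{-1}\prec\tau^{-2}.
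\]
The Schur test, with weights $J_\gamma^{-1/2}$, now bounds the Gram matrix.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{master}]
It remains to treat a term with a run of $m_1$ outgoing pins. Incoming runs follow by taking adjoints. Expand all factors $1-{\rm in}$ and $1-{\rm out}$, and apply the result to a function $\psi$. By \eqref{list} and Cauchy--Schwarz, we may remove the projections on the left and take the $\ell^2$ sum over their labels. This costs $T_*^{O(m)}$. A projection on the right which belongs to a pin of the run may be summed over an independent label, as this only adds nonnegative terms.

For each $\zeta$ we are left with $\sum_\beta\|\mathfrak l(U_\beta)\|^2$, where $\mathfrak l$ is a linear map into a Hilbert space. Lemma~\ref{sieve} bounds this by $h^{-\eta}\tau^{-1}\|\mathfrak l\|_\HS^2$. The pins outside the run have bounded row and column norms, and propagators preserve the Hilbert--Schmidt norm. Hence $\|\mathfrak l\|_\HS^2$ is at most a constant times the sum of $\|({\rm col}\,\cL)P\psi\|^2$, where $P$ runs over the products of the projections on the right. Integrate over $\zeta$ and use \eqref{list} again.
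\end{proof}

\subsection{Two consequences}
Write $S[Y]=\sum V_aYV_a$, which multiplies the kernel of $Y$ by $c(x,y)$. By \eqref{weyl} and the locality of the $V_a$,
\begin{equation}\label{basic}
\|S[\chi_0^2]\|\ll1,\qquad\|S[(1+|H|)^{-1}]\|\prec1,\qquad\int\Big(\sum e_aV_a\Big)^2\ll\delta_1|e|^2 .
\end{equation}
Call $L_a=\chi V_a\chi$ a \emph{leg}. A \emph{chain} $Y_{\mathbf a}$ is a product of $j_0$ legs, separated by factors $\chi_1U(s_i)$ with $s_i$ as in Proposition~\ref{master}. Further windows are allowed.

\begin{cor}\label{frame}
For $j_0$ large, $\sum_{\mathbf a}|\tr(ZY_{\mathbf a})|^2\ll h^{-\eta}\tau^{-1}\|Z\|_\HS^2$ for all $Z$.
\end{cor}
\begin{proof}
Let $y_k$ be $\tn\cdot^2$ of the map $Z\mapsto(\tr ZY_{\mathbf a})_{\mathbf a}$, for $k$ legs. By \eqref{weyl} and \eqref{basic}, for one leg the squared norm is $O(\tau\delta_1)$ for every $\zeta$. Apply Proposition~\ref{master} to the last propagator. The column is $O(1)$. The row is the tensor product of the maps for one leg and for $k-1$ legs. So $y_k\ll h^{-\eta}(\tau^{-1}+\delta_1y_{k-1})$, and we iterate.
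\end{proof}

\begin{cor}\label{entries}
Let $Y_{\mathbf a}$ be a product of forward propagators of total duration $O(T_*)$. It may contain boundedly many legs, and families of cutoffs whose symbols have bounded square sum. Suppose that each uninterrupted propagator carries a window $\chi_1$, and that the one at some end lasts at least $s_*$. Then
\[
\tn{(Y_{\mathbf a}(x,y))_{\mathbf a}}^2\ll h^{-\eta}\tau .
\]
\end{cor}
\begin{proof}
If one propagator is long, use Proposition~\ref{master} and \eqref{weyl}. Otherwise the total duration is $O(\log\tau)$. Insert pins at intervals $\asymp T_0$ throughout. None is erased. By \eqref{list} and Cauchy--Schwarz, the left side is at most $T_*^{O(1)}\sup_\zeta\sum_{\beta,\mathbf a}|Y_{\beta,\mathbf a}(x,y)|^2$. Each $\beta$ carries at most $h^{-\eta}$ geodesics. A leg multiplies the amplitude by an average of $V_a$ along the geodesic, and these averages have bounded square sum. Now use Lemma~\ref{wkb} and \eqref{count}.
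\end{proof}

Combining this with the second bound in \eqref{weyl}, we get for $s_*\le|s|\ll T_*$
\begin{equation}\label{return}
\tn{\tr\chi^2U(s)}\ll h^{-\eta}\tau^{1/2},\qquad\tn{\,\|S[\chi^2U(s)]\chi_0\|_\HS}^2\ll h^{-\eta}\tau\delta_1 .
\end{equation}
The same holds with higher powers of $\chi$.

\subsection{The conditions (a), (b), (d)}\label{sec:abd}
The compression to $|H|\le\Omega$ changes $S[G]$ and its analogue in $K$ by $O(1/\delta_1\Omega)$. Recentering will be justified at the end. For $|z|\le3$ and $\im z\ge t/2$, write
\[
G(z)=G^\flat+\frac i{\chi(z)^2}\int_{s_*}^\infty e^{isz}\chi^2U(s)\,ds .
\]
Then $G^\flat$ is an integral of $U(s)$ over $0\le s\le2s_*$, with weight $ie^{isz}$ near $s=0$, and $|G^\flat|\ll(1+|H|)^{-1}$. Times beyond $T_*$ are negligible. Weyl's law and \eqref{return} give $\langle G\rangle=i+O(h^{c\varepsilon})$. Hence $\langle w^2\rangle\prec1$, and the density hypothesis of Proposition~\ref{crit} holds.

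For a function $f$ of $H$, let $R(f)$ denote either $S[f]$ or $\sum V_afV_c\otimes e_{ca}$. For $s\ge T_1:=A_1\log\tau$, Proposition~\ref{master} and \eqref{basic} give $\|R(\chi^2U(s))\|\ll h^{-\eta}\delta_1^{1/2}$. For shorter times the norm is $O(1)$. Therefore $\|S[w^2]\|\prec1$, which gives $\cS[1]\prec u$ and $\tr\Gamma\prec1$.

By Egorov's theorem, $S[U(s)]=U(s)\Op(c(x(0),x(s)))+O(h^{1/2})$ for $|s|\le2s_*$. With \eqref{norm}, this yields $t\|w(S[G^\flat]-i)w\|\ll h^{c\varepsilon}$.

Let $R$ be any of the remaining short time terms: $R(\chi^2U(s))$ with $s_*\le s\le T_1$, or the second kind of $R(G^\flat)$. Then $\|R\|\prec1$, and the partial trace of $\chi_0R^*R\chi_0$ is $O(h^{-\eta}\tau\delta_1)$. For $S$ this is \eqref{return}, and for the second kind it follows from \eqref{weyl} and \eqref{basic}. Apply Proposition~\ref{master} to the context $Z\mapsto RZR^*$, which runs backward for time $T_1+O(1)$. It gives
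\[
\|R\chi^2U(s)R^*\|\ll h^{-\eta}\delta_1^{1/2}\qquad (A_2\log\tau\le|s|\le T_*).
\]
Hence $\|Rw\|\prec1$, and $t\|wRw\|\prec t^{1/2}$. Integrating over the short times proves (b).

Finally, \eqref{weyl} and \eqref{basic} bound the Gram matrix of the uncentered letters by $t^{-C}\delta_1$. So $|b|\ll t^{-C}\delta_1^{1/2}$, and recentering is negligible. Also $\|\cC\|_\HS\le D(\|\Gamma\|\tr\Gamma)^{1/2}\ll Dt^{-C}\delta_1^{1/2}$, which gives (d).

\section{The spectral gap}\label{sec:gap}

It remains to prove (c). Now $v_0$ is random as well. We work with maps on Hilbert--Schmidt operators, and ``small'' means $O(h^{c\varepsilon})$. Put
\[
\bJ[Y]=\sum L_aYL_a,\qquad\Lambda[Y]=\chi^2\tr(\chi^2Y)/N,\qquad\bJ^\circ=\bJ-\Lambda,
\]
\[
\bU(s,s')[Y]=\chi^2U(s)\,Y\,U(-s')\chi^2 .
\]
Then $\bJ\ge0$, because $c(x,y)\ge0$, and $\|\bJ\|\ll1$.

By \eqref{norm} and Weyl's law, $\bJ^\circ[f(H)]$ is small, relative to $\sqrt N$, if $f$ is bounded in $L^2$ and has Fourier support in $|s|\le2s_*$. With \eqref{return}, this shows that
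\begin{equation}\label{eigen}
\bJ^\circ\Lambda,\qquad\bJ^\circ\bU(s,s')\Lambda,\qquad\Lambda\bU(s,s')\bJ^\circ\qquad\text{are small.}
\end{equation}
In particular $\bJ^\circ=T^2+\text{small}$, for some $T\ge0$ with $T^2\le\bJ+\text{small}$.

Let $\bM[Y]=\E\,U(\ell)YU(-\ell)$, with $\ell$ as in \eqref{mix} and $L=\lfloor C_2\alpha\log\tau\rfloor$. The event $\ell\notin[L/2,2L]$ may be discarded. Let $A_3$ be large, and write $\bU_i=\bU(s_i,s_i')\bM$ with $A_3\log\tau\le s_i,s_i'\le T_*$.

\begin{prop}\label{sharp}
For $j=100j_0$, the operator
\[
\mathbf B=\bJ^{1/2}\bU_1\bJ\cdots\bJ\bU_j\,\bJ^\circ\,\bU_{j+1}\bJ\cdots\bJ\bU_{2j}\bJ^{1/2}
\]
satisfies $\E\|\mathbf B\|_\HS^2\ll h^{c\varepsilon}$.
\end{prop}

\subsection{Deduction of (c)}
Let $w_1^2=\sum_{y\le1}\im G(E+iy)=\int f(s)U(s)\,ds$, so that $|f(s)|\prec e^{-t|s|}$. We have $w\ll w_1\chi^2+(1+|H|)^{-1/2}$. In $\cS^\circ$, a term in which one of the four weights is $(1+|H|)^{-1/2}$ is $\prec t^{1/2}$, by the bounds $\|S[w^2]\|,\langle w^2\rangle\prec1$. So it suffices to show that the positive operator
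\[
\mathbf Z=\iint f(s)\overline{f(s')}\,T\bU(s,s')T\,ds\,ds'
\]
has norm $\prec1$.

Apply Proposition~\ref{master} to the context given by multiplication by $\sqrt{c(x,y)}$ on both sides. Its row and column are $O((\tau\delta_1)^{1/2})$. Thus $T\bU(s,s')T$ is small if one of $|s|,|s'|$ is at least $A_4\log\tau$, and either the other is at most $A_3\log\tau$ or the signs are opposite. In the latter case both propagators run forward, after taking adjoints if necessary.

The same estimate shows that one factor $w_1^2\chi^2$ between the two $T$'s gives a norm $\prec1$. On the pair of energies $(x,y)$, the multiplier $1-\bM$ is $O(L|x-y|)$, which cancels one of the two singular weights. We may therefore insert $\bM$ at a cost $\prec1$. Altogether $\mathbf Z=\mathbf A+\mathbf A^*+\mathbf R$, with $\|\mathbf R\|\prec1$ and
\[
\mathbf A=\iint_{s,s'\ge A_3\log\tau}f(s)\overline{f(s')}\,T\bU(s,s')\bM T\,ds\,ds' .
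\]

By \eqref{eigen}, all but one of the factors $\bJ^\circ$ in $\mathbf A^{2j}$ may be replaced by $\bJ$. Proposition~\ref{sharp} and Markov's inequality then give $\|\mathbf A^{2j}\|\le1$ with probability $1-o(1)$. This holds for all $E$ at once, since only $|f|$ enters.

Since $\mathbf Z\ge0$, there is $1\le y\prec1$ with $\operatorname{Re}\mathbf A\ge-y/2$. So $\mathbf E=y(\mathbf A+y)^{-1}$ has norm at most $2$. The identity
\[
1+\mathbf A/y=\sum_{i<2j}(1-\mathbf E)^i+(\mathbf A/y)^{2j}\mathbf E^{2j-1}
\]
gives $\|\mathbf A\|\prec1$. This proves (c).

\subsection{Two strands}
We turn to Proposition~\ref{sharp}. Write $\|\mathbf B\|_\HS^2=\tr(\bJ^\circ\mathbf X)$. By \eqref{eigen}, the second $\bJ^\circ$, which occurs in $\mathbf X$, may be replaced by $\bJ$. We must then show that $\E\tr(\bJ\mathbf X)-\E\tr(\Lambda\mathbf X)$ is small. We call the displayed $\bJ$ the \emph{junction}.

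Expanding the legs gives $\tr(\bJ\mathbf X)=\sum_{\mathbf a}\tr Y_{\mathbf a}\,\overline{\tr Y'_{\mathbf a}}$. The two cyclic products $Y_{\mathbf a},Y'_{\mathbf a}$ are the \emph{strands}. Each has a forward half, centered at the junction, and a backward half. Each quarter contains many disjoint chains, or their adjoints. Corollary~\ref{frame} has two consequences.
\begin{enumerate}
\item[(i)] If a portion $Z$ of a strand leaves some chain untouched, then $\sum|\tr Y_{\mathbf a}|^2\ll h^{-\eta}\tau^{-1}\sum\|Z\|_\HS^2$.
\item[(ii)] The map on operators defined by a pair of chains has Hilbert--Schmidt norm $O(h^{-\eta})$. So a change of norm $x$ near the junction changes the trace by $O(h^{-\eta}x)$.
\end{enumerate}

Cover $X$ by balls $B$ of radius $\delta_2$. Take a partition of unity in position and direction at scale $\delta_2$, and average it along the flow of $g_*$ over a time $s_*$. This gives symbols $\vartheta_\cT\ll\delta_2$, with sum one, each supported in a tube $\cT$ through one of the balls. Let $\vartheta_\cT^+$ equal one on $\cT$, enlarged by a constant factor in width and by $s_*$ in length. Let $\vartheta_\cT^-$ be its time reverse. For fixed $B$, these have bounded overlap.

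By Egorov's theorem, $\bJ$ is an average of short propagators times pseudodifferential operators on $X\times X$. Their symbols are bounded by $\iint c(x(r),y(r'))\,dr\,dr'$, over the times in the windows. This is $O(\delta_1/\phi)$ if the two trajectories cross at unoriented angle $\phi$. For $\phi\ge\delta_2$ it is small.

So, up to a small error, we may insert $\sum_\cT\vartheta_\cT\otimes(\vartheta_\cT^++\vartheta_\cT^-)$. Here $\vartheta_\cT$ acts on the first strand at time $50s_*$ after the junction, and $\vartheta_\cT^\pm$ acts on the second at time $\pm50s_*$. The interval of length $40s_*$ around the passage of a strand through $B$ is its \emph{block}. We move the cutoffs to the start of the blocks by Egorov's theorem. We place windows $\chi_1$, taken from the $\bU_i$, at the ends of the blocks.

\subsection{Inserting a kick}
For each ball, let $\omega_1,\dots,\omega_6$ be the monomials of degree at most two in the coordinates $x/\delta_2$, multiplied by a radial bump on a large multiple $B'$ of $B$. Their line integrals determine an unoriented line passing near $B$, and give an embedding of the space of such lines. This is clear in the Euclidean plane, and persists for small $\delta_2$. A \emph{kick} adds $\sum\lambda_i\omega_i$ to $\varphi_1$, where $\lambda$ has a smooth density at scale $h^{2\alpha}$.

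\begin{lem}\label{insert}
Suppose that the cutoffs $\vartheta_\cT\otimes\vartheta_\cT^\pm$ have been inserted. Applying the same random kick to the two blocks, and nowhere else, changes the expected trace by $O(h^{-\eta}\delta_2^{1/2})$. This remains true if one other kick has already been inserted in this way.
\end{lem}
\begin{proof}
Fix $B$. Applied to the whole of both strands, the kick is a Cameron--Martin shift of norm $O(h^\alpha)$, up to $O(h^\infty)$. By (i) it changes the expectation by $O(h^{\alpha-\eta})$, which we can sum over the $O(\delta_2^{-2})$ balls. We must remove the kick outside the blocks.

Cut each strand into legs, windows and propagators of duration at most $s_*$. Let $\Theta$ be a cutoff to the trajectories which meet $B'$ within time $O(s_*)$. For each factor $Y$, the kicked and unkicked versions satisfy $\tilde Y-Y=(\tilde Y-Y)\Theta+O(h^\infty)$, and likewise on the left. Telescope outward from the block, up to the antipode on each side. Each error term then contains a portion $\Theta Y_{\mathbf a}\Theta$, where $Y_{\mathbf a}$ is an unkicked arc adjacent to the block. It leaves untouched a chain which is wholly kicked or wholly unkicked.

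By G\aa rding's inequality,
\[
\Theta^*\Theta\ll\delta_2^{-1}\int_{|r|\ll s_*}U(-r)\mathbf 1_{2B'}U(r)\,dr+O(h^{1/2}).
\]
The arc, extended by these propagators, has $\sum_{\mathbf a}|Y_{\mathbf a}(x,y)|^2\ll h^{-\eta}\tau$. If it stays in the forward half, this is Corollary~\ref{entries}. Otherwise it contains a chain, and we use Corollary~\ref{frame}.

The arc may pass through an earlier kicked block. Then its cutoffs count as the families $\delta_2^{-1/2}\vartheta_\cT$ and $\delta_2^{1/2}\vartheta_\cT^+$. On the universal cover the earlier kick modifies the metric in one ball, so Lemma~\ref{wkb} still applies.

Hence $\sum\|\Theta Y_{\mathbf a}\Theta\|_\HS^2\ll h^{-\eta}\tau\delta_2^2$. For the other strand we use $\|\Theta\chi_0\|_\HS^2\ll\tau\delta_2$. By (i), Cauchy--Schwarz and $\vartheta_\cT\ll\delta_2$, the total error is
\[
\ll h^{-\eta}\cdot\delta_2^{-2}\cdot\delta_2\cdot\delta_2\cdot\delta_2^{1/2}.\qedhere
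\]
\end{proof}

\subsection{The effect of a kick}
We now lose powers $h^{-O(\varepsilon)}$ freely, since all errors will be powers of $h^\alpha$. We may restrict to $|H|\le h^{-\alpha/4}$ by a smooth cutoff $\psi(H)$.

Conjugate $H$, in a flow box around $\cT$, to $D_r$ on $L^2(\mathbb R_r\times\mathbb R_y)$. Up to $O(h^\alpha)$, the kicked propagator through the block is the free one composed with $1\otimes S_\lambda$. Here $S_\lambda$ has the kernel $(2\pi h)^{-1/2}e^{i\phi_\lambda(y,p)/h}$, from the momentum to the position representation. The gradient $\partial_\lambda\phi_\lambda$ is, to leading order, given by the line integrals of the $\omega_i$. So integration by parts in $\lambda$ gives, for $k\le100$,
\begin{equation}\label{kick}
\E_\lambda\,e^{i(\phi_\lambda(y,p)-\phi_\lambda(y',p'))/h}\ll\Big(1+\frac{|y-y'|+|p-p'|}{h^{1-2\alpha-O(\varepsilon)}}\Big)^{-k}.
\end{equation}

Consider first the terms with $\vartheta_\cT^-$. Since $H$ is real, the second strand undergoes the transpose of $S_\lambda$. The averaged kernel is $(2\pi h)^{-1}$ times \eqref{kick}, and it maps the variables $(p,y')$ to $(y,p')$. By the Schur test its norm is $O(h^{1-5\alpha})$. The junction lies between the two blocks, but we may treat its $h^{-O(\varepsilon)}$ legs one at a time. By (ii), these terms are negligible.

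For the terms with $\vartheta_\cT^+$, the same kernel maps $(p,p')$ to $(y,y')$. We may cut it off to $|y-y'|+|p-p'|\le h^{1-3\alpha}$, with error $O(h^\alpha)$ in Hilbert--Schmidt norm. As a function of $y$ and $(y-y')/h$, it then has derivatives of order $k\le100$ bounded by $h^{-O(\alpha k)}$. So the output is pseudodifferential in $y$. In the variable $r$, any kernel is a superposition of translations times multiplications.

Call an operator \emph{slow} if it has the form
\[
\int_{|\sigma|\ll s_*}U(\sigma)\Op(a_\sigma)\psi(H)\,d\sigma,
\]
where the $C^{100}$ norms of the $a_\sigma$ are $h^{-O(\alpha)}$, after normalization by $\sqrt N$. Let $\bK$ be the kicked block, averaged over $\lambda$ and summed over $\cT$. We have shown that, up to $O(h^{\alpha/10})$, the range of $\bK$ consists of slow operators. By symmetry the same is true for $\bK^*$. The kick does not affect $r$. So for $\bK\bJ$, and after further windows, only $|\sigma|\le s_*/2$ occurs.

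\subsection{Proof of Proposition~\ref{sharp}}
Move the factor $\bM$ of $\bU_{j+1}$ to just after the first block. Choose $C_2$ so that $e^{-cL}$ in \eqref{mix} beats the powers $h^{-O(\alpha)}$ above. This does not depend on $\alpha$. Then take $\alpha$ so small that Egorov's theorem holds up to time $2L$, for slow symbols, with error $O(h^{1/2})$.

After time $\ell$, a slow operator is thus of the same form, with symbols $a_\sigma\circ\Phi_{-\ell}$. So we may again insert $\sum\vartheta_\cT\otimes\vartheta_\cT^+$. By Lemma~\ref{insert} we may then insert a second kick. Up to free propagation and windows, the junction has become
\[
\mathbf O=\bK\,\bM\,\bK\,\bJ .
\]

The second $\bK$ tests its input only against slow operators. By the trace formula for short times, such a pairing is an integral of correlations of the symbols. So \eqref{mix} allows us to replace each $a_\sigma$ by its mean. The input of the second $\bK$ is then a function of $H$ with Fourier support in $|s|\le s_*/2$.

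Away from the ball, a kicked propagator commutes with such functions, and the cutoffs sum to one on them. So $\bK$ and $\bK^*$ fix them, up to a small error. It follows that the range of $\mathbf O$ consists of these functions. It also follows that $\mathbf O^*$ acts on them as $\bJ$ does, which is as $\Lambda$ does.

Therefore $\mathbf O$ differs by a small error from the same product with $\bJ$ replaced by $\Lambda$ and with no kicks or cutoffs. By (ii), $\E\tr(\bJ\mathbf X)-\E\tr(\Lambda\mathbf X)$ is small. \qed

\medskip
Together with \S\ref{sec:abd}, this proves Proposition~\ref{start}, and hence Theorem~\ref{main}.

\end{document}
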